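\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[letterpaper,margin=32mm]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Pone{{\mathbb P^1}}
\newcommand\Rat{{\mathbf{Rat}}}
\newcommand\Per{{\mathbf{Per}}}
\newcommand\II{{\mathscr I}}
\newcommand\LL{{\mathscr L}}
\newcommand\EE{{\mathscr E}}
\newcommand\eps{\varepsilon}

\begin{document}
\title{Irreducibility of spaces of rational maps with prescribed critical orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  Degree-$d$ rational maps with $k$ critical points of prescribed periods form an irreducible variety as soon as $d\ge4k+4$, whatever the periods. The same holds for arbitrary relations between $k$ critical orbits as soon as $d\ge10k+4$. For $k$ attracting cycles of periods at least $3$ with prescribed non-zero multipliers, we obtain irreducibility for all $d\ge3$ and $k\le2d-3$, that is, down to curves in moduli space.
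\end{abstract}
\maketitle

\section{Introduction}
Let $\Rat_d\subset\mathbb P^{2d+1}$ be the variety of complex rational maps of degree $d$. The subvarieties that matter most in dynamics are those on which some of the $2d-2$ critical points have prescribed orbits. The basic example is
\begin{multline*}
  \Per_d(n_1,\dots,n_k)=\{(f,c_1,\dots,c_k):f\in\Rat_d,\ c_i\text{ is critical of exact period }n_i,\\
  \text{and the }k\text{ cycles are distinct}\}.
\end{multline*}
Its equations have degrees exponential in the $n_i$. We show that the periods are nevertheless irrelevant, once enough critical points are left free.

\begin{mainthm}\label{thm:main}
  If $d\ge4k+4$, then $\Per_d(n_1,\dots,n_k)$ is irreducible for all $n_1,\dots,n_k\ge1$. If $d\ge10k+4$, then every portrait generated by $k$ simple critical points defines an irreducible variety of degree-$d$ maps.
\end{mainthm}

The second statement covers relations $f^a(c_i)=f^b(c_j)$ of all kinds and lengths: periodic orbits, preperiodic orbits, and collisions between orbits. It is made precise in~\S\ref{ss:marked}, where we also allow multiple critical points. If the cycles are attracting but not superattracting, one free critical point suffices.

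\begin{mainthm}\label{thm:attracting}
  Let $d\ge3$ and $1\le k\le2d-3$. For $1\le i\le k$, let $n_i\ge3$ and $0<|\lambda_i|<1$. The tuples $(f,z_1,\dots,z_k)$, with $f\in\Rat_d$ and with the $z_i$ in distinct cycles of exact periods $n_i$ and multipliers $\lambda_i$, form a smooth irreducible variety of dimension $2d+1-k$.
\end{mainthm}

For $k=2d-3$ these varieties are curves modulo conjugacy; one more attracting cycle would leave only finitely many conjugacy classes.

The problem goes back to Milnor, who posed it for one periodic critical point of a quadratic rational map~\cite{milnor:quadratic} or of a cubic polynomial~\cite{milnor:cubic}. Arfeux and Kiwi~\cite{arfeux-kiwi} solved it for cubic polynomials. Buff, Epstein and Koch~\cite{bek} treated a prefixed critical point in both families, and Ramadas~\cite{ramadas} reduced the quadratic case to the irreducibility of Gleason polynomials. All of these results concern a single critical orbit. For cycles with no condition on their multipliers, irreducibility follows from work of Bousch, Lau--Schleicher and Morton~\cite{bousch,lau-schleicher,morton}. For general portraits, Doyle and Silverman~\cite{doyle-silverman} constructed the moduli spaces and computed their dimensions.

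Bartholdi~\cite{bartholdi} proved the topological counterpart of Milnor's question for bicritical branched coverings, and proposed to study other portraits. He also conjectured that rational maps capture the topology of his spaces in a range growing with $d$, as in Segal's theorem~\cite{segal}. Theorem~\ref{thm:main} is a connectedness theorem for the rational maps themselves, in a range of this kind. It does not reach the loci on which most critical points are constrained, such as the bicritical curves of~\cite{bartholdi}, and Theorem~\ref{thm:attracting} says nothing about the multiplier $0$.

\subsection{Spaces of marked maps}\label{ss:marked}
A \emph{portrait} $\Pi=\langle A,A^\circ,F,\deg\rangle$ consists of finite sets $A^\circ\subset A$ and maps $F\colon A^\circ\to A$ and $\deg\colon A^\circ\to\{1,2,\dots\}$. We assume $A=A^\circ\cup F(A^\circ)\ne\emptyset$. Elements outside $A^\circ$ are \emph{ends}, and elements without a preimage are \emph{sources}. Set
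\[\Rat_d(\Pi)=\{(f,z):f\in\Rat_d,\ z\colon A\hookrightarrow\Pone,\ f(z_a)=z_{F(a)},\ \deg_{z_a}f\ge\deg(a)\text{ for }a\in A^\circ\}.\]
We call $z_a$ the \emph{position} of $a$. The expected dimension of $\Rat_d(\Pi)$ is
\[D=2d+1+\#A-\sum_{a\in A^\circ}\deg(a).\]
A \emph{skeleton} of $\Pi$ is a subset $\Sigma\subset A^\circ$ containing
\begin{enumerate}
\item[(i)] every $a$ with $\deg(a)>1$;
\item[(ii)] every $a$ whose image is an end or has a second preimage;
\item[(iii)] at least one element of each cycle of $F$.
\end{enumerate}
We write $s=\#\Sigma$ and $w=\sum_{\sigma\in\Sigma}\deg(\sigma)$. These numbers ignore the lengths of the orbits.

\begin{mainthm}\label{thm:portrait}
  If $\Pi$ has a skeleton with $d\ge w+2s+4$, then $\Rat_d(\Pi)$ is non-empty and irreducible, of dimension $D$.
\end{mainthm}

This implies Theorem~\ref{thm:main}. For $\Per_d(n_1,\dots,n_k)$, the critical points form a skeleton with $s=k$ and $w=2k$. Say that $\Pi$ is \emph{generated by $k$ simple critical points} if $k$ elements have degree $2$, the other elements of $A^\circ$ have degree $1$, and the forward orbits of those $k$ elements cover $A$. There are then at most $k$ sources. If $m_b$ is the number of preimages of $b$, we have $\sum_{m_b\ge1}(m_b-1)=\#\text{sources}-\#\text{ends}$, so at most $2k$ elements are of type (ii). Every cycle contains an element of type (i) or (ii). Hence there is a skeleton with $s\le3k$ and $w\le4k$.

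\subsection{Sketch of proof}
We work at the boundary of $\Rat_d$ in $\mathbb P^{2d+1}$, where maps acquire \emph{holes}, in DeMarco's terminology~\cite{demarco:boundary}. An orbit that falls in a hole may continue anywhere.
\begin{enumerate}
\item Freeze the positions of $\Sigma\cup F(\Sigma)$. The conditions at $\Sigma$ become linear, and only $r\le s$ equations remain, one for each orbit segment joining two frozen points.
\item The multiples of a fixed map $g$ of lower degree form a linear subspace of the boundary. A dimension count forces every component of $\Rat_d(\Pi)$ to accumulate on it, with one hole whose location $t$ is free.
\item Many marked points may lie in that hole. Each of them satisfies a local equation $(z_a-t)u_a=\eps$, where $\eps=0$ is the boundary. By moving $t$ to a zero of $u_a$, we pass to an adjacent boundary divisor on which $a$ has left the hole. For a suitable choice no other point enters it, so the hole can be emptied.
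\item An empty hole can be put anywhere, and we use it to cut one of the $r$ segments. Theorem~\ref{thm:portrait} follows by induction on $r$.
\item For Theorem~\ref{thm:attracting}, a degeneration with one hole shows that the multiplier map has irreducible general fibres. Quasiconformal deformation then reaches every attracting fibre.
\end{enumerate}
The plan of first forcing a degeneration and then connecting the degenerations is that of Harris's solution of the Severi problem~\cite{harris}. In step (3) we choose a point of maximal return time, an idea also used in~\cite{arfeux-kiwi}. Degenerations with one hole were recently applied to multipliers by Gorbovickis~\cite{gorbovickis:degenerations}.

\section{Maps with holes}
Fix a portrait $\Pi$ with skeleton $\Sigma$. Elements of $\Sigma\cup F(\Sigma)$ are called \emph{anchors}. The set $Y=F(\Sigma)\setminus\Sigma$ contains all ends.

An element of $A^\circ\setminus\Sigma$ has degree $1$, is the only preimage of its image, and eventually lands in $\Sigma$. Thus $A^\circ\setminus\Sigma$ splits into maximal orbit segments, the \emph{chains}, and different chains land on different elements of $\Sigma$. The first element of a chain is either in $Y$ or a source; its other elements are not anchors. Let $y_1,\dots,y_r$ be the elements of $Y$ that begin a chain, so $r\le s$. A source is in $\Sigma$, or begins a chain landing on an element of $\Sigma$ that is neither a source nor periodic. Therefore
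\begin{equation}\label{eq:count}
  \#\text{sources}+\#\text{cycles}\le s.
\end{equation}

\subsection{The incidence scheme}
A point of $\mathbb P^{2d+1}$ is a pair $\varphi=(P:Q)$ of binary forms of degree $d$. Its \emph{holes} are the common zeros of $P$ and $Q$. For a form $H$ we write $H\varphi=(HP:HQ)$. Formulas are written in an affine coordinate $X$, chosen so that the points under discussion are finite.

The \emph{equation at $a\in A^\circ$} says that $P-z_{F(a)}Q$ vanishes to order at least $\deg(a)$ at $z_a$. If $z_a$ is not a hole, this is the condition appearing in $\Rat_d(\Pi)$. Let $\II_d(\Pi)$ be the scheme of pairs $(\varphi,z)\in\mathbb P^{2d+1}\times(\Pone)^A$ that satisfy all these equations and in which the anchors have distinct positions. Its components have dimension at least $D$, and $\Rat_d(\Pi)$ is an open subscheme.

Let $\LL_d$ be defined in the same way, keeping only the anchors and the equations at $\Sigma$. For fixed positions of the anchors these equations are linear, and for $d\ge w$ they are independent, by Hermite interpolation. They define a projective space $L_d$ of dimension $2d+1-w$. So $\LL_d$ is a projective bundle over a configuration space, and $\dim\LL_d=D+r$. The projection $\II_d(\Pi)\to\LL_d$ is proper. It is finite wherever $P$ and $Q$ are not proportional, since the remaining positions are obtained by solving backwards along the chains.

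Near a point of $\mathbb P^{2d+1}$ with a simple hole, we write
\[\varphi=G+\frac\eps{X-t},\quad\text{meaning}\quad(P:Q)=((X-t)P_1+\eps Q_1:(X-t)Q_1),\quad G=(P_1:Q_1).\]
Here $t$ is the zero of $Q$ near the hole. The triple $(G,t,\eps)\in\mathbb P^{2d-1}\times\C^2$ is a system of local coordinates, and the hole persists exactly when $\eps=0$. If $\deg(a)=1$ and $z_a$ is near $t$, the equation at $a$ reads
\begin{equation}\label{eq:node}
  (z_a-t)\,u_a=\eps,\qquad\text{where }u_a=z_{F(a)}-G(z_a).
\end{equation}

\subsection{A test map}
Fix distinct positions for the anchors. Let $\Phi_0=\prod_{\sigma\in\Sigma}(X-z_\sigma)^{\deg(\sigma)}$, and let $h$ be the polynomial of degree less than $w$ that satisfies the equations at $\Sigma$. If $\Phi$ is a monic multiple of $\Phi_0$ of degree $m$, and $T\ne0$, then
\begin{equation}\label{eq:poly}
  g_T=h+T\Phi
\end{equation}
is an element of $L_m$ without holes.

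\begin{lem}\label{lem:test}
  For $e\ge w+s+3$ there is $g\in L_e$, without holes, such that:
  \begin{enumerate}
  \item[(a)] the points $z_\sigma$ $(\sigma\in\Sigma)$ and $g^j(z_y)$ $(y\in Y,\ j\ge0)$ are pairwise distinct;
  \item[(b)] there are $s+3$ disjoint discs, containing no anchor, each of which $g$ maps onto $\Pone$;
  \item[(c)] for every $n\ge1$, the union of these discs contains a cycle of exact period $n$ without critical points.
  \end{enumerate}
\end{lem}
\begin{proof}
  In~\eqref{eq:poly} take $m=e$ and $\Phi/\Phi_0$ such that the numbers $|\Phi(z_y)|$ are distinct and non-zero. For $j\ge1$, $g_T^j(z_y)$ is a polynomial in $T$ of degree $1+e+\dots+e^{j-1}$, with leading coefficient $\Phi(z_y)^{e^{j-1}}$. So none of the countably many coincidences excluded by (a) holds identically on $L_e$, and (a) holds on a dense subset.

  Take $g_0\in L_{e-s-3}$, without holes and different from the identity. Choose $s+3$ small disjoint discs $\Delta_i$ about general points $t_i$, whose closures avoid the anchors and all the sets $g_0(\overline\Delta_j)$. Let $g=(P:Q)\in L_e$ have no holes, satisfy (a), and be close to $\prod(X-t_i)\,g_0$. For every $v\in\Pone$, the form $P-vQ$ has a zero near each $t_i$. This gives (b). For $v\in\overline\Delta_j$ it has exactly one zero in $\Delta_i$, so $g$ has univalent inverse branches $\Delta_j\to\Delta_i$ with relatively compact images. Composing them along a primitive word of length $n$ gives (c).
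\end{proof}

\subsection{Good points}\label{ss:good}
From here to the end of~\S\ref{s:empty} we assume
\begin{equation}\label{eq:range}
  d\ge w+s+r+4.
\end{equation}
Let $C$ be an irreducible component of $\Rat_d(\Pi)$, with closure $\overline C$ in $\II_d(\Pi)$. Fix positions of the anchors that occur at some point of $C$. Put $e=d-r-1$, take $g$ as in Lemma~\ref{lem:test}, and let $O$ be the set of points listed in Lemma~\ref{lem:test}(a). Note that $g(O)\subset O$, and that $g$ is injective on $O\setminus\{z_\sigma:\sigma\in\Sigma\}$. By (b),
\begin{equation}\label{eq:preimages}
  \text{every point of }\Pone\text{ has at least }s+2\text{ preimages under }g\text{ outside }O.
\end{equation}

A point of $\overline C$ is \emph{good} if its anchors have the fixed positions and $\varphi=(X-t)Hg$, with $t\notin O$ and $\deg H=r$.

\begin{lem}\label{lem:good}
  Good points exist. At a good point:
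  \begin{enumerate}
  \item[(a)] The zeros $p_1,\dots,p_r$ of $H$ are simple, and $p_l$ lies on the $g$-orbit of $z_{y_l}$. The positions of the chain of $y_l$ follow that orbit up to $p_l$, and the next position is not $g(p_l)$.
  \item[(b)] If $y$ is an end, then $z_y$ is not a hole, and neither $z_y$ nor $g(z_y)$ is the position of an element other than $y$.
  \end{enumerate}
\end{lem}
\begin{proof}
  The points of $\overline C$ with the fixed anchors project onto a closed subvariety of $L_d$ of codimension at most $r$. For fixed $t\notin O$, the pairs $(X-t)Hg$ form a linear subspace of $L_d$ of dimension $r$. The two must meet.

  The chain of $y_l$ lands in $\Sigma$, while the $g$-orbit of $z_{y_l}$ avoids every $z_\sigma$. So the chain leaves that orbit, and it can only do so at a hole $p_l\in O$. The $r$ orbits are disjoint, so these holes account for all zeros of $H$. This proves (a).

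  Following chains, we see that the position of a non-anchor is an iterated $g$-preimage of $t$, of some $p_l$, or of some $z_\sigma$. (A point counts as an iterated preimage of itself.) The $g$-orbit of an end contains none of these points, and no anchor other than its first point. This proves (b).
\end{proof}

Near a good point, the holes $t,p_1,\dots,p_r$ give local functions $\eps,\eps_1,\dots,\eps_r$. Let $S$ be the set of nearby points of $\overline C$ with the same anchors and with $\varphi=(X-t')Hg$ for some $t'$. It is finite over the $t'$-line, so $\dim S\le1$.

\begin{lem}\label{lem:slice}
  We have $\dim C=D$. If $V$ is an irreducible analytic germ in $\overline C\cap\{\eps=0\}$ at a good point, then
  \[\dim(V\cap S)\ge\dim V-(D-2),\]
  and the inequality is strict if some $\eps_l$ vanishes on $V$.
\end{lem}
\begin{proof}
  Where $\eps$ and all $\eps_l$ vanish, $\varphi=(X-t')H'g'$ with $g'$ near $g$. The holes avoid the $z_\sigma$, so $g'$ and the anchors define a point of $\LL_e$. By Lemma~\ref{lem:good}(a), the chain of $y_l$ still leaves its $g'$-orbit at the same step, so the zeros of $H'$ are determined by this point of $\LL_e$. Hence $S$ is cut out of $\overline C\cap\{\eps=0\}$ by the $r$ equations $\eps_l=0$, followed by $\dim\LL_e=D-r-2$ equations fixing a point of $\LL_e$. This gives both inequalities, and also $\dim C\le D$.
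\end{proof}

\section{Emptying a hole}\label{s:empty}
The heart of the proof is the following.

\begin{prop}\label{prop:empty}
  There is $(G,z)\in\Rat_{d-1}(\Pi)$ such that $((X-t)G,z)\in\overline C$ for all $t\in\Pone$.
\end{prop}

Consider the variety of pairs consisting of a point of $\overline C$ and one of its holes $t$. Near a good point, paired with its hole $t\notin O$, this variety is the hypersurface $\eps=0$ of $\overline C$. An irreducible component $\EE$ containing such a pair is called a \emph{good divisor}. It has dimension $D-1$. On $\EE$ we write $\varphi=(X-t)G$, and we set
\[J=J(\EE)=\{a\in A:z_a=t\text{ identically on }\EE\}.\]
The set $J$ contains no anchor. For $a\in A^\circ\setminus J$, the pair $G$ satisfies the equation at $a$, everywhere on $\EE$. For $a\in A$, let $\tau(a)$ be the least $m\ge1$ with $F^m(a)\in J$, and let $\tau(a)=\infty$ if there is none.

By Lemma~\ref{lem:slice}, $G$ has no hole at a general point of $\EE$. By the same lemma, $\EE$ contains a complete irreducible curve $\Gamma$ on which the anchors are fixed, $\varphi=(X-t)Hg$ with $H$ as at a good point, and $t$ takes all values. We call any such $\Gamma$ a \emph{test curve}. Its points with $t\notin O$ are good. An element $a\in A$ is \emph{rigid} if $z_a$ is constant on $\Gamma$, and \emph{mobile} otherwise.

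\begin{lem}\label{lem:curve}
  On a test curve:
  \begin{enumerate}
  \item[(a)] if $a$ is rigid and not an end, then $z_a$ is an iterated $g$-preimage of some $p_l$ or $z_\sigma$;
  \item[(b)] if $a\notin J$ is mobile, then $\tau(a)<\infty$ and $z_{F^j(a)}=g^j(z_a)$ for $j\le\tau(a)$;
  \item[(c)] no position is identically equal to $g(t)$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Anchors are rigid, and satisfy (a) by Lemma~\ref{lem:good}. At a general point of $\Gamma$, follow the chain of a non-anchor $a$ up to the first element $F^m(a)$ that sits at a hole or belongs to $\Sigma$. Then $z_{F^j(a)}=g^j(z_a)$ for $j\le m$, and $g^m(z_a)$ is $t$, some $p_l$, or some $z_\sigma$. These identities hold along all of $\Gamma$, which gives (a) and (c). If $g^m(z_a)=t$, then $F^m(a)\in J$, since otherwise the equation for $G$ would put $F^{m+1}(a)$ at $g(t)$. This gives (b).
\end{proof}

The next lemma rules out collisions of marked points. It uses McMullen's theorem~\cite{mcmullen}; see also~\cite[\S2]{dujardin-favre}. If the iterates of every critical point form a normal family on an irreducible algebraic family of rational maps, then the maps are all conjugate or are all flexible Latt\`es maps. The induction in the proof is the usual one for producing postcritically finite maps; compare~\cite{demarco:kawa}.

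\begin{lem}\label{lem:collision}
  Let $V\subset\EE$ be a closed irreducible subvariety, invariant under M\"obius conjugation, that contains a good point and on which $G$ generically has no hole. Assume that the pairs $(G,z)$ over $V$ form a family of dimension at least $D-2$. Assume also that the $G$-orbit of every $z_a$ is finite or contains the position of an end. If the forward $F$-orbits of two elements $a\ne b$ are disjoint from $J$, then $z_a\ne z_b$ generically on $V$.
\end{lem}
\begin{proof}
  Suppose $z_a=z_b$ on $V$. Neither element is an end, by Lemma~\ref{lem:good}(b). Their images have the same position on $V$. The images are distinct elements, since otherwise $a$ and $b$ would be anchors with the same position. Repeating this, we may assume that $a$ and $b$ are fixed by some $F^n$.

  On $C$, the points $z_a,z_b$ are distinct fixed points of $\varphi^n$. If they coincide on $\EE$, they form a multiple fixed point of $G^n$ there, because $\varphi\to G$ locally uniformly away from $t$. If not, they are distinct fixed points of $G^n$ on $\EE$ that merge on $V$. In both cases $G^n$ has a multiple fixed point throughout the closure $W$ of our family in $\Rat_{d-1}\times(\Pone)^A$. Postcritically finite maps have no parabolic cycle, so it suffices to find one in $W$.

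  The points $z_\sigma$ account for $\sum(\deg(\sigma)-1)$ critical points of $G$. Pass to a finite cover of $W$ on which the remaining ones are marked. Call these critical points, together with the ends, \emph{loose}. There are $D-5$ loose points. So $\dim W\ge3+\nu$, where $\nu$ is the number of loose points that are not identically preperiodic. We show by induction on $\nu$ that every closed irreducible invariant subvariety satisfying this inequality contains a postcritically finite map.

  This is clear if $\nu=0$. Let $\nu>0$. If one of the $\nu$ points is preperiodic at some parameter, pass to a component of the hypersurface defined by that relation. This lowers the dimension by one and $\nu$ by at least one. Otherwise every loose point is either always or never preperiodic. By Montel's theorem, the iterates of all critical points are then normal, and McMullen's theorem applies. Latt\`es maps are postcritically finite. If instead the maps are all conjugate, then, as the dimension exceeds $3$, some fibre over a fixed map is complete and of positive dimension. All marked points are determined up to finite ambiguity by the map and the ends, so some end takes all values on this fibre. It is then sometimes preperiodic and sometimes not, a contradiction.
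\end{proof}

\begin{lem}\label{lem:step}
  If $\EE$ is a good divisor with $J(\EE)\ne\emptyset$, there is a good divisor $\EE'$ with $J(\EE')\subsetneq J(\EE)$.
\end{lem}
\begin{proof}
  Fix a test curve $\Gamma\subset\EE$, and choose $i\in J$ with $\tau(i)$ maximal. We shall choose a good point $\omega\in\Gamma$ at which $g(t)=z_{F(i)}$. Given $\omega$, let $N$ be an irreducible component through $\omega$ of the locus $G(t)=z_{F(i)}$ in $\EE$. It is invariant under conjugation, and has dimension $D-2$ by Lemma~\ref{lem:curve}(c). At a general point of $N$, the map $G$ has no hole. Otherwise $N$ would contain a test curve, by Lemma~\ref{lem:slice}, contradicting Lemma~\ref{lem:curve}(c).

  Call $a\notin J$ an \emph{intruder} if $z_a=t$ identically on $N$. Anchors are not intruders. Suppose that there is no intruder. Near $\omega$, take a branch of the hypersurface $u_i=0$ of $\overline C$ that contains a branch of $N$. By~\eqref{eq:node} it lies in $\eps=0$, so it is a branch of a good divisor $\EE'\supset N$. Then $J(\EE')\subset J$. Moreover $i\notin J(\EE')$, by Lemma~\ref{lem:curve}(c) applied to $\EE'$, since $G(z_i)=z_{F(i)}$ there.

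  It remains to choose $\omega$ so that there is no intruder. Recall that, generically on $N$, we have $G(z_a)=z_{F(a)}$ for $a\in A^\circ\setminus J$, and $G(t)=z_{F(i)}$.

  \smallskip\emph{Case 1: $\tau(i)=\infty$.} Then $F(i)$ is rigid. By~\eqref{eq:preimages} we may choose $t\notin O$ with $g(t)=z_{F(i)}$, and we let $\omega$ be any point of $\Gamma$ over $t$.

  Let $a$ be an intruder. If $\tau(a)=m<\infty$, then $F^j(i)$ and $F^j(a)$ have the same position on $N$ for $j\le m$. By Lemma~\ref{lem:good}(b), no end occurs among these elements. So $F^m(i)$ is defined, and is an intruder with $\tau=\infty$. We may therefore assume $\tau(a)=\infty$. Now $F(a)$ and $F(i)$ are distinct, have the same position on $N$, and have orbits disjoint from $J$. On $N$, the $G$-orbit of any $z_b$ follows $F$ until it meets $J$, if it does, and from then on follows the orbit of $F(i)$. So it is finite or contains the position of an end. This contradicts Lemma~\ref{lem:collision}.

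  \smallskip
  From now on $\tau(i)=n<\infty$. Write $x_m=z_{F^m(i)}$ for $0\le m\le n$. Since $x_0=x_n=t$, we regard this as a sequence indexed by $\Z/n$. On $N$ it is the $G$-orbit of $t$. Put
  \[B=\{b\notin J:\tau(b)=n\}.\]
  A backward $F$-orbit of $b\in B$ cannot meet $J$, by the maximality of $n$. So $\tau$ increases along it, and it stops at a source, which determines $b$. Hence $\#B\le\#\text{sources}$.

  We claim that, if there is an intruder $a$, then one of the following holds at $\omega$:
  \begin{enumerate}
  \item[($\alpha$)] the sequence $(x_m)$ has a period smaller than $n$;
  \item[($\beta$)] $z_b=t$ for some $b\in B$;
  \item[($\gamma$)] the periodic sequence of positions along some cycle of $F$ disjoint from $J$ is a shift of $(x_m)$.
  \end{enumerate}
  Indeed, if ($\alpha$) fails, then $t$ has exact period $n$ under $G$ generically on $N$. If $\tau(a)<\infty$, then $n$ divides $\tau(a)$, and $b=F^{\tau(a)-n}(a)$ gives ($\beta$). If $\tau(a)=\infty$, then $z_{F^j(a)}=x_j$ for all $j$. The orbit of $a$ meets no end, by Lemma~\ref{lem:good}(b), so it enters a cycle, which gives ($\gamma$). The elements of such a cycle are rigid, by Lemma~\ref{lem:curve}(b).

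  \smallskip\emph{Case 2: $F(i)$ is mobile.} Then $x_m=g^{m-1}(x_1)$ on $\Gamma$, for $1\le m\le n$. On a smooth complete curve covering $\Gamma$, the $e$ branches of $g^{-1}(x_1)$ become distinct non-constant functions. As $e>\#B$, one of them, $\xi$, differs from all the $z_b$ with $b\in B$. Choose a point at which $\xi$ belongs to the period-$n$ cycle of Lemma~\ref{lem:test}(c), and let $\omega$ be its image in $\Gamma$. There $t=g^n(\xi)=\xi\notin O$ and $g(t)=x_1$.

  Condition ($\alpha$) fails, because the period is exactly $n$. The cycle contains no $p_l$ and no $z_\sigma$. By Lemma~\ref{lem:curve}(a), ($\gamma$) fails, and so does ($\beta$) for rigid $b$. For mobile $b\in B$ we have $g^n(z_b)=g^n(\xi)$ identically, and $g^n$ is injective near our periodic point. So $z_b=t$ at $\omega$ would force $z_b=\xi$ identically.

  \smallskip\emph{Case 3: $F(i)$ is rigid.} By Lemma~\ref{lem:curve}(b), there is $\kappa$ with $1\le\kappa<n$ such that $x_1,\dots,x_\kappa$ are constant on $\Gamma$, while $g^{n-m}(x_m)=t$ for $\kappa<m\le n$. As $x_{\kappa+1}\ne g(x_\kappa)$, the point $x_\kappa$ is one of the holes $p_l$. So the $g$-orbit of $x_1$ contains some $p_l$, and $x_1$ is not periodic under $g$.

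  By~\eqref{eq:preimages} there are at least $s+2$ values $t\notin O$ with $g(t)=x_1$. For each, choose a point of $\Gamma$ over $t$, and let $(x^t_m)$ be the sequence there. For $\kappa<m\le n$ we have $x^t_m\notin O$, since $t\notin O$. Thus the set
  \[I=\{m\in\Z/n:x^t_m\in\{p_1,\dots,p_r\}\}\]
  is independent of $t$. It contains $\kappa$ and none of $\kappa+1,\dots,n$.

  At most one value of $t$ satisfies ($\alpha$). Indeed, suppose that $x^t$ and $x^{t'}$ have periods $\rho$ and $\rho'$, proper divisors of $n$. Then $I$ is invariant under translation by $\delta=\gcd(\rho,\rho')$, so $\kappa>n-\delta$. All multiples of $\delta$ strictly between $0$ and $n$ therefore index terms independent of $t$. In particular $t=x_\rho$ and $t'=x_{\rho'}$. If $\rho\ne\rho'$, then $\rho+\rho'<n$, and the two periodicities give $x_{\rho'}=x_{\rho+\rho'}=x_\rho$. In either case $t=t'$.

  Each $b\in B$ satisfies ($\beta$) for at most one value of $t$. This is clear if $b$ is rigid. If $b$ is mobile, then $g^n(z_b)=t$, so $z_b=t$ would make $x_1$ periodic.

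  Each cycle satisfies ($\gamma$) for at most one value of $t$. Otherwise $x^t$ and $x^{t'}$, with $t\ne t'$, are shifts of one another, and take the value $t$ equally often. They agree on $1,\dots,\kappa$, and $x^t_n=t\ne x^{t'}_n$. So $x^{t'}_m=t$ for some $\kappa<m<n$. Then $g^{n-m}(t)=t'$, which again makes $x_1$ periodic.

  By~\eqref{eq:count}, at most $s+1$ values of $t$ are excluded. Any remaining value gives the required point $\omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:empty}]
  By Lemmas~\ref{lem:good} and~\ref{lem:step}, there is a good divisor $\EE$ with $J=\emptyset$. Then $(G,z)\in\II_{d-1}(\Pi)$ on $\EE$. Let $C'$ be the closure of the set of these pairs. It contains a pair $(Hg,z)$ coming from a good point. As in the proof of Lemma~\ref{lem:slice}, the $r$ equations $\eps_l=0$ cut $\II_{d-1}(\Pi)$ down, near this pair, to a set finite over $\LL_e$. Hence $\dim C'\le r+\dim\LL_e=D-2$. Since $\dim\EE=D-1$, we get $\EE=C'\times\Pone$. At a general point of $C'$, the map $G$ has no hole, and $z$ is injective by Lemma~\ref{lem:collision} with $V=\EE$.
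\end{proof}

\section{Proof of Theorem~\ref{thm:portrait}}
We prove by induction on $r$ that, under~\eqref{eq:range}, the scheme $\Rat_d(\Pi)$ is non-empty, irreducible, generically smooth, and of dimension $D$. This suffices, since $r\le s$.

\subsection{The case $r=0$}
Here $Y$ is the set of ends. We use a second induction, on the number of non-anchors. If there are none, $\Rat_d(\Pi)$ is a non-empty open subset of $\LL_d$. Otherwise let $a$ be the first element of a chain, and put $b=F(a)$. Let $\Pi^-$ be the portrait obtained by deleting $a$. It has the same skeleton and the same $D$, and $b$ is one of its sources.

Take $g=g_T$ as in~\eqref{eq:poly}, of degree $d-1$, with $\Phi/\Phi_0$ general and $T$ large. Let $\Delta$ be a fixed disc about $0$ containing the anchors and the zeros of $\Phi$. Then $g^{-1}(\Delta)\subset\Delta$, and $g$ sends the ends outside $\Delta$. As $T\to\infty$, the finite critical points of $g$ other than the $z_\sigma$ converge to critical points of $\Phi$ at which $\Phi\ne0$. So they too are sent outside $\Delta$.

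Consequently, given distinct positions in $\Delta$ satisfying the equations for $g$, the position of a source has $d-1$ simple preimages in $\Delta$, none of them marked. Working backwards along the chains, we obtain $(g,z)\in\Rat_{d-1}(\Pi^-)$ in which no non-anchor is critical, and $g^{-1}(z_b)$ consists of $d-1$ unmarked points.

Let $\ell\subset\II_d(\Pi^-)$ be the curve of points $((X-t)g,z)$ with $t$ unmarked. Along $\ell$, the scheme $\II_d(\Pi^-)$ is \'etale over $\LL_d$. So $\ell$ consists of smooth points and lies in the closure of $\Rat_d(\Pi^-)$. Its preimage $\tilde\ell$ in $\II_d(\Pi)$ consists of the curve $z_a=t$ and the $d-1$ curves $z_a\in g^{-1}(z_b)$. The first meets all the others, so $\tilde\ell$ is connected.

The scheme $\II_d(\Pi)$ is smooth along $\tilde\ell$. Away from the crossings it is \'etale over $\LL_d$, and nearby general points lie in $\Rat_d(\Pi)$. At a crossing, equation~\eqref{eq:node} has differential $-d\eps$. This is non-zero on $\LL_d$, as one sees by adding a multiple of $\Phi_0$ to $P$. Hence only one component of $\II_d(\Pi)$ meets $\tilde\ell$.

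Every component of $\Rat_d(\Pi)$ has dimension at least $D$ and finite fibres over $\Rat_d(\Pi^-)$, which is irreducible of dimension $D$. So it dominates $\Rat_d(\Pi^-)$, and its closure meets $\tilde\ell$ by properness. This settles the case $r=0$.

\subsection{Cutting a chain}
Let $r\ge1$, and put $y=y_1$. Let $\Pi'$ be obtained by removing $y$ from $A^\circ$, so that $y$ becomes an end. Then $\Pi'$ has the same skeleton and anchors as $\Pi$, and $r$ drops by one. So~\eqref{eq:range} holds for $\Pi'$ in degree $d-1$. By induction, $\Rat_{d-1}(\Pi')$ is irreducible, generically smooth, and of dimension $D-1$. Placing a hole at $y$ defines an embedding
\[\iota\colon\Rat_{d-1}(\Pi')\to\II_d(\Pi),\qquad\iota(G,z)=((X-z_y)G,z).\]

Let $C$ be a component of $\Rat_d(\Pi)$. Take $(G,z)$ from Proposition~\ref{prop:empty}, and put $t=z_y$. Near this point of $\overline C$, the zero set of the function $z_y-t$ has dimension $D-1$. By~\eqref{eq:node} it lies in $\eps=0$. No other marked point is near $t$, so this zero set lies in the image of $\iota$. It follows that $\overline C$ contains the whole image of $\iota$.

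Now let $(G,z)$ be a general point of $\Rat_{d-1}(\Pi')$. Then $G(z_y)\ne z_{F(y)}$, by Lemma~\ref{lem:good}(b) applied to $\Pi'$. Work in the coordinates $(G,t,\eps,z)$ at $\iota(G,z)$. On $\eps=0$, the equations at elements other than $y$ are equivalent to those of $\Pi'$ for $G$. These have independent differentials and do not involve $t$. The equation at $y$ has differential $u_y\,d(z_y-t)-d\eps$, with $u_y\ne0$. Hence $\II_d(\Pi)$ is smooth of dimension $D$ at $\iota(G,z)$.

Near this point the locus $\eps=0$ is the image of $\iota$, of dimension $D-1$. So the unique component of $\II_d(\Pi)$ through $\iota(G,z)$ meets $\Rat_d(\Pi)$. It is the closure of every component $C$, and the induction is complete.\qed

\section{Proof of Theorem~\ref{thm:attracting}}
Let $W$ be the variety of tuples $(f,z_1,\dots,z_k)$, with the $z_i$ in distinct cycles of exact periods $n_i$ and multipliers different from $1$. It is \'etale over $\Rat_d$. Let $\Lambda=(\Lambda_1,\dots,\Lambda_k)\colon W\to\C^k$ be the multiplier map.

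We use two facts from~\cite{gorbovickis}, the first of which rests on~\cite{lau-schleicher,morton}. In any degree $m\ge2$, mark at most $2m-2$ distinct cycles of given periods at least $3$. Then the variety of such marked maps is irreducible, and the multipliers are algebraically independent on it. This variety is non-empty, since a general map has at least $2m-2$ cycles of each period at least $3$.

\begin{lem}\label{lem:generic}
  The general fibre of $\Lambda$ is non-empty and irreducible.
\end{lem}
\begin{proof}
  Let $K$ be the algebraic closure of $\C(\Lambda)$ in $\C(W)$. We must show $K=\C(\Lambda)$. Fix $j$, and put $n=n_j$. Consider a general map $g$ of degree $d-1$, equipped with cycles of periods $n_i$ for $i\ne j$, a critical point $c$, and a backward orbit $v_2\mapsto\dots\mapsto v_n=c$. Let $E$ be the function field of a component of the variety of these data. Put $v=g(c)$ and $u=v_2-g(v)\ne0$.

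  We deform $g$ to $f=g+\eps/(X-t)$, with $t$ near $v$. The marked cycles persist. For a new parameter $\eta$, put $\zeta_0=c+\eps\eta$ and $\zeta_1=f(\zeta_0)$, and let $\zeta_2$ be the point of $f^{-(n-2)}(\zeta_0)$ near $v_2$. By~\eqref{eq:node}, $\zeta_0$ has period $n$ if $(\zeta_1-t)(\zeta_2-g(\zeta_1))=\eps$. Since $u\ne0$, the implicit function theorem solves this equation for $t$. The parameters $(g,\eta,\eps)$ can be recovered locally from $(f,\zeta_0)$ when $\eps\ne0$, so we have parametrized an open subset of $W$. Expanding in $\eps$ gives an embedding $\C(W)\subset E(\eta)((\eps))$.

  For $i\ne j$, the constant term of $\Lambda_i$ is the corresponding multiplier of $g$. For $\Lambda_j$, we have
  \[f'(\zeta_0)=\eps\bigl(g''(c)\eta-(c-v)^{-2}\bigr)+O(\eps^2),\qquad f'(\zeta_1)=-u^2/\eps+O(1),\]
  and the other $n-2$ factors tend to the non-zero numbers $g'(v_m)$. So the constant term of $\Lambda_j$ is a polynomial in $\eta$ of degree one over $E$.

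  As $k-1\le2(d-1)-2$, these $k$ constant terms are algebraically independent. The $\eps$-adic valuation is therefore trivial on $\C(\Lambda)$, hence on $K$, and taking constant terms embeds $K$ in $E(\eta)=E(\Lambda_j)$. It follows that $K\subset E_0(\Lambda_j)$, where $E_0$ is the algebraic closure of $\C(\Lambda_i:i\ne j)$ in $E$.

  Every hypersurface of $\C^k$ along which $K$ ramifies is thus a union of lines parallel to the $j$th axis. This holds for every $j$, so there is no such hypersurface. By purity of the branch locus and simple connectivity of $\C^k$, we get $K=\C(\Lambda)$.
\end{proof}

We now use the standard quasiconformal deformation of multipliers. Let $x=(f,z)\in W$ have multipliers $0<|\lambda_i'|<1$, and let $\operatorname{Re}\alpha_i>-1$. On the basin of the $i$th cycle, pull back the Beltrami form of $\zeta\mapsto\zeta|\zeta|^{\alpha_i}$ by a K\oe nigs coordinate. Extend it by zero elsewhere. This form is $f$-invariant. Its normalized integrating map conjugates $x$ to a point $x_\alpha\in W$, which depends holomorphically on $\alpha$ and has multipliers $\lambda_i'|\lambda_i'|^{\alpha_i}$. In particular $\Lambda$ is a submersion at $x$. So the fibre $Z=\Lambda^{-1}(\lambda)$ of the theorem is smooth of dimension $2d+1-k$, if it is non-empty.

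Let $U$ be a small polydisc about $\lambda$. Then $\Lambda^{-1}(U)$ is non-empty and connected. Indeed, $\Lambda$ is open there, and has non-empty connected fibres over a dense connected subset of $U$, by Lemma~\ref{lem:generic}. For $x\in\Lambda^{-1}(U)$ put
\[\alpha_i=\frac{\log(\lambda_i/\Lambda_i(x))}{\log|\Lambda_i(x)|},\qquad\varrho(x)=x_\alpha\in Z,\]
and let $\psi_x$ be the conjugacy from $x$ to $\varrho(x)$. The map $\varrho$ is the identity on $Z$. We do not claim that it is continuous, only that the connected component of $Z$ containing $\varrho(x)$ is a locally constant function of $x$.

To see this, let $x_m\to x$. The maps $\psi_{x_m}$ are uniformly quasiconformal, so along a subsequence they converge to a quasiconformal map $\psi$. Then $\varrho(x_m)$ converges to the conjugate $x'\in Z$ of $x$ by $\psi$. K\oe nigs coordinates converge locally uniformly on the marked basins of $x$. So the Beltrami forms converge almost everywhere on those basins, and $\psi$ has the same Beltrami form as $\psi_x$ there.

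Thus $\psi\circ\psi_x^{-1}$ conjugates $\varrho(x)$ to $x'$, and is conformal on the marked basins. Multiplying its Beltrami form by $\theta\in[0,1]$ gives a path in $Z$ from $\varrho(x)$ to $x'$. Since components of $Z$ are open, $\varrho(x_m)$ eventually lies in the component of $\varrho(x)$ along our subsequence. The sequence $x_m$ was arbitrary, so the claim follows.

As $\Lambda^{-1}(U)$ is non-empty and connected, so is $Z$. Being smooth, $Z$ is irreducible.\qed

\end{document}
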